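# Euler products with all of Langlands' functional equations

Claude

*Autonomous unpublished manuscript*

A. Selberg [18] proposed that $L$-functions be recognized by their analytic behaviour alone. A Dirichlet series $F(s)=\sum a_F(n)n^{-s}$ with $a_F(1)=1$ belongs to his class $\mathcal S$ when it has the following properties. We write $s=\sigma+it$, $\overline F(s)=\overline{F(\bar s)}$ and $\Gamma_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2)$.

- $a_F(n)\ll_\epsilon n^\epsilon$ for every $\epsilon>0$.
- For some integer $m$, the function $(s-1)^mF(s)$ is entire of finite order.
- For some $\gamma(s)=q^{s/2}\prod_j\Gamma_{\mathbb R}(\lambda_js+\mu_j)$ with $q,\lambda_j>0$ and $\operatorname{Re}\mu_j\ge0$, the function $\Phi=\gamma F$ satisfies $\Phi(s)=\omega\overline\Phi(1-s)$ with $|\omega|=1$. The degree of $F$ is $\sum\lambda_j$.
- $\log F$ is a Dirichlet series supported on prime powers, with coefficients $O(n^\theta)$ for some $\theta<\frac12$.

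The elements of $\mathcal S$ are expected to be automorphic and to obey the Riemann hypothesis; a sharper formulation, with tempered polynomial Euler factors, is in [6]. J. Kaczorowski and A. Perelli have proved automorphy in degrees below $2$ (see [10]). In every degree the class shares some of the rigidity of automorphic forms. Extending [14] and [9], K. Soundararajan [19] showed, under a weak condition at squares of primes, that $F$ is determined by the numbers $a_F(p)$ even if $O(x^{1/2-\delta})$ of the primes up to $x$ are discarded. For cusp forms on $\mathrm{GL}_2$ one may discard a set of positive density [16], but the proof uses Rankin–Selberg products, about which Selberg's axioms say nothing.

It is therefore natural to strengthen the axioms by requiring analytic continuation and functional equations for all the $L$-functions that R. P. Langlands [11] attaches to an Euler product. In this note we show that from degree five onwards even this implies neither automorphy, nor the Riemann hypothesis, nor multiplicity one outside a set of density zero.

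Let $G$ be a compact connected Lie group whose Lie algebra is simple and not of type $A_2$. Let $\mathcal R$ be the set of its non-trivial irreducible representations, and suppose that these all have dimension at least $5$. Examples are $\mathrm{SU}(n)$ and $\mathrm{SO}(n)$ for $n\ge5$, $\mathrm{USp}(2n)$ for $n\ge3$, and the exceptional groups. Given elements $A_p\in G$, a representation $\rho$ with dimension $D$ and character $\chi_\rho$, and a primitive Dirichlet character $\psi$ of conductor $f$, put
$$L(s,\rho,\psi)=\prod_p\det\big(1-\psi(p)\rho(A_p)p^{-s}\big)^{-1},\qquad L(s,\rho)=L(s,\rho,1).$$
By a *functional equation* for $(\rho,\psi)$ we mean a number $\omega$ of modulus $1$ together with a factor
$$\gamma(s)=q^{s/2}\prod_{j=1}^D\Gamma_{\mathbb R}(\lambda_js+\mu_j),\qquad q\ge f^D,\quad 1\le\lambda_j\le2,\quad\mu_j\ge0. \tag{1}$$
Its *size* is $\big(q\prod_j(1+\mu_j)\big)^{1/D}$. We always require that $(\bar\rho,\bar\psi)$ be assigned the same factor $\gamma$ and the number $\bar\omega$.

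**Theorem.** *There are a number $\Lambda$ and a set of primes $\mathcal E$, both depending only on $G$, with*
$$\#\{p\in\mathcal E:\ p\le x\}\ll x^{79/80}, \tag{2}$$
*for which the following holds. Assign to each pair $(\rho,1)$ with $\rho\in\mathcal R$ any functional equation of size at least $\Lambda$. Then for every $g\in G$ there is a sequence $(A_p)$ with $A_2=g$ such that, for all $\rho\in\mathcal R$:*

*(i) $\Phi(s)=\gamma(s)L(s,\rho)$ is entire, is bounded in vertical strips, and satisfies $\Phi(s)=\omega\overline\Phi(1-s)$;*

*(ii) in $\sigma>\frac34$ the series $\sum_p\chi_\rho(A_p)p^{-s}$ converges and $L(s,\rho)\ne0$;*

*(iii) $L(s,\rho)$ has a zero with $\sigma>\frac35$.*

*For $p\notin\mathcal E$ the element $A_p$ does not depend on $g$.*

*Suppose further that every $\rho\in\mathcal R$ has dimension at least $560$, and that functional equations of size at least $\Lambda$ are assigned to all pairs $(\rho,\psi)$. Then we may also arrange that every $L(s,\rho,\psi)$ satisfies (i).*

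Thus the functions $L(s,\rho)$, with $\rho$ running over all representations of $G$, form a subclass of $\mathcal S$ that is closed under Rankin–Selberg products and under symmetric and exterior powers. By (ii) the $A_p$ obey the Sato–Tate law, and for irreducible $\rho$ and $\tau$ we have Selberg's orthonormality relations
$$\sum_{p\le x}\frac{\chi_\rho(A_p)\overline{\chi_\tau(A_p)}}p=1_{\rho=\tau}\log\log x+O_{\rho,\tau}(1).$$
Nevertheless the Riemann hypothesis fails for every $\rho\in\mathcal R$.

Varying $g$ gives distinct $F,F'\in\mathcal S$ with the same functional equation and the same Euler factors outside $\mathcal E$. So the exponent $\frac12-\delta$ in [19] cannot be replaced by $\frac{79}{80}$. Selberg's orthonormality conjecture is also false for $\mathcal S$ as a whole, since it would force $\sum_p|a_F(p)-a_{F'}(p)|^2/p$ to diverge. Varying the $\lambda_j$ shows incidentally that every real number $d\ge5$ is a degree.

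The case of most interest is that of the functional equations predicted by Langlands.

**Corollary.** *Let $n\ge5$. Let $\pi_\infty$ be an irreducible representation of $\mathrm{PGL}_n(\mathbb R)$ whose parameter $\varphi:W_{\mathbb R}\to\mathrm{SU}(n)$ is given on $\mathbb C^\times$ by $\varphi(z)=\operatorname{diag}((z/|z|)^{\nu_j})$, where $\max|\nu_j|$ is sufficiently large in terms of $n$. Then there is a continuum of non-automorphic representations $\pi=\pi_\infty\otimes\bigotimes_p\pi_p$, with every $\pi_p$ unramified and tempered, having the following property. For every non-trivial irreducible representation $\rho$ of $\mathrm{SL}_n(\mathbb C)$, the completed Langlands $L$-function of $(\pi,\rho)$ is entire, is bounded in vertical strips, and satisfies its predicted functional equation. If $n\ge560$ we may require the same of all its twists by Dirichlet characters.*

For comparison, twists of the standard $L$-function by all cusp forms of rank at most $n-2$ do detect automorphy [5]. Our argument does not reach $n=3$ or $4$, and it says nothing against the usual conjectures for automorphic $L$-functions.

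To obtain the Corollary take $G=\mathrm{SU}(n)$, and let $\pi_p$ have Satake parameter $A_p$. The representation $\rho\circ\varphi$ is a sum of characters of order at most two and of representations induced from characters $(z/|z|)^l$. Hence the predicted gamma factor has the form (1), with $q=f^D$, $\lambda_j=1$, and one $\mu_j\ge\frac12|\langle w,\nu\rangle|$ for each weight $w$ of $\rho$. Passing to $(\bar\rho,\bar\psi)$ preserves this factor and inverts the root number.

At least half of the weights of $\rho$, counted with multiplicity, are non-zero, because no vector of weight zero is a highest weight vector. Each non-zero weight has a permutation $w$ with $|\langle w,\nu\rangle|\ge\frac12\max|\nu_j|$. So the size is at least $(\frac14\max|\nu_j|)^{1/(2n!)}$, and the Theorem applies. By Harish-Chandra's finiteness theorem (see [4]), only countably many automorphic representations unramified at all primes have archimedean component $\pi_\infty$. Since $A_2$ is arbitrary, the Corollary follows.

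Our construction builds on several earlier ideas. E. Hecke [7] found that a functional equation of large conductor can have an infinite-dimensional space of solutions, if no Euler product is demanded. Random Euler products continue to $\sigma>\frac12$, as in the work of H. Helson [8]. K. Seip [17], I. Bochkov and R. Romanov [3], and J. Andersson [1] prescribed the zeros of Euler products by making the coefficients imitate a given function on short intervals; their products satisfy no prescribed functional equation. We steer all the characters of $G$ at once by a gradient, in the spirit of J. Moser [13].

We shall use the theorem of Baker, Harman and Pintz [2] that $(x,x+x^{0.525}]$ contains $\gg x^{0.525}/\log x$ primes for large $x$. For the assertions about twists, and only for those, we also use the theorem of the recent preprint [15] that no Dirichlet $L$-function vanishes in $\sigma>\frac78$.

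We turn to the proof of the Theorem, treating the untwisted and twisted cases together. Each $L$-function will be factored as $BK$. Here $B$ is holomorphic, zero-free and of slow growth somewhat to the left of $\sigma=\frac34$, while $K$ is an Euler product that imitates a Mellin transform $M$ of our choice. Then $B(K-M)$ continues to the left. We find a small function $R$ such that $B(K-M+R)$ satisfies the functional equation exactly, and a fixed point theorem lets us arrange that $R=M$.

Let $\mathcal I$ be the set of pairs $\iota=(\rho,\psi)$ under consideration, so that $\psi=1$ and $f=1$ in the untwisted case. Put $\bar\iota=(\bar\rho,\bar\psi)$ and $w_\iota=2^{-D}f^{-3}$. Let $\vartheta=\frac59$ in the untwisted case and $\vartheta=\frac{15}{16}$ in the twisted case. Put $\delta=\frac29$ if $D<100$ and $\delta=\frac1{80}$ otherwise, and write $\sigma_0=\frac34-\delta$. Then
$$\sigma_0\ge\tfrac14+\tfrac\vartheta2\ge\tfrac{19}{36},\qquad\delta D\ge\tfrac{10}9,\qquad\text{and }\ \delta D\ge7\ \text{ in the twisted case.} \tag{3}$$
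Implied constants depend only on $G$. We shall choose a small $\varepsilon>0$, then a large $Y_0$, and finally $\Lambda$. The letter $C$ denotes constants that may depend on $G$ and $Y_0$, but not on $\iota$ or $\Lambda$.

We begin by constructing $K$. Fix a large absolute constant $x_0$ and put $x_{j+1}=x_j+x_j^\vartheta$. We call the intervals $I=(x_j,x_{j+1}]$ *blocks*, and write $x_I$ for the left endpoint of $I$. By [2] each block contains $\gg x_I^\vartheta/\log x_I$ primes. A *step function* is a function $c$ on the primes that vanishes for $p\le x_0$ and takes a constant value $c(I)$ on each block. We attach to it the norm given by
$$N(c)^2=\sum_p\frac{|c(p)|^2\log p}{\sqrt p}\gg\sum_I|c(I)|^2x_I^{\vartheta-1/2} \tag{4}$$
and the Euler product
$$K(s)=\exp\Big(\sum_pc(p)p^{-s}\Big)=\sum_nk(n)n^{-s}.$$
Cauchy's inequality gives $\sum|c(p)|p^{-3/4}\ll N(c)$. Hence for $N(c)\le1$ we have
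$$\sum_{n>1}|k(n)|n^{-3/4}\ll N(c),\qquad\sum_{n>1}|k(n)|^2n^{-1/2}\ll N(c)^2. \tag{5}$$

Given a function $u$ on $(x_0,\infty)$, put $[u]^2=\int_{x_0}^\infty|u(x)|^2x^{-1/2}\log^2x\,dx$. We determine a step function $c$ by the conditions
$$\sum_{n\in I}k(n)=\int_Iu(x)\,dx\qquad\text{for every block }I. \tag{6}$$
The prime factors of a composite $n\in I$ are at most $x_I$. So (6) gives each $c(I)$ in turn as a polynomial, with real coefficients, in finitely many of the integrals of $u$ over blocks. We claim that if $[u]$ is sufficiently small then
$$N(c)\ll[u]. \tag{7}$$

For a sequence $S=(S_I)$ write $\|S\|_*^2=\sum_I|S_I|^2x_I^{-1/2-\vartheta}\log^2x_I$. We first show that for any step function with $N(c)\le1$,
$$\Big\|\sum_{n\in I,\ n\text{ composite}}|k(n)|\Big\|_*\ll N(c)^2. \tag{8}$$
Consider the integers $n=p_1\cdots p_r$ with $\sqrt n\ge p_1\ge\dots\ge p_r>x_0$. For these $\log p_1\ge(\log n)/r$ and $\log p_2\ge(\log n)/(2r)$, so that $\log^2n\le2r^2\prod_j\log p_j$. Summing over such $n$ gives
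$$\sum|k(n)|^2n^{-1/2}\log^2n\le\sum_{r\ge2}\frac{2r^2N(c)^{2r}}{r!}\ll N(c)^4,$$
and Cauchy's inequality in each block shows that their contribution to (8) is acceptable.

The remaining composites are $n=ap$ with $p>a>1$, and for them $k(n)=k(a)c(p)$. If such an $n$ lies in $I$, the interval $I/a$ has length $\gg x_I^{1/18}$. By the Brun–Titchmarsh inequality it contains $\ll x_I^\vartheta/(a\log x_I)$ primes. Since $\log x_I\ll\log p$, Cauchy's inequality gives, for each $a$,
$$\Big\|\sum_{p\in I/a,\ p>a}|c(p)|\Big\|_*\ll a^{-3/4}N(c).$$
Multiplying by $|k(a)|$ and summing by means of (5), we obtain (8).

Now let $c$ be defined by (6), and let $N_j$ be the norm of its restriction to the first $j$ blocks. We have $\|\int_Iu\|_*\ll[u]$. Using (6), (8) and the lower bound for the number of primes in a block, we find that $N_j\le C_0([u]+N_{j-1}^2)$ whenever $N_{j-1}\le1$, with an absolute constant $C_0\ge1$. If $4C_0^2[u]\le1$, induction gives $N_j\le2C_0[u]$. This proves (7).

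The purpose of (6) is to continue the function
$$U(s)=K(s)-1-\int_{x_0}^\infty u(x)x^{-s}\,dx\qquad(\sigma>\tfrac34)$$
to the left. For $Y=2^jx_0$, let $U_Y$ be the contribution to $U$ of the blocks with $Y\le x_I<2Y$. The function $V(x)=\sum_{1<n\le x}k(n)-\int_{x_0}^xu$ vanishes at the ends of every block. Therefore $U_Y(s)=s\int V(x)x^{-s-1}dx$, the integral being taken over these blocks. For $x\in I$ we have
$$|V(x)|^2\ll x_I^\vartheta\Big(\sum_{n\in I}|k(n)|^2+\int_I|u|^2\Big),$$
so by (5) and (7) the integral of $|V|^2$ over these blocks is $\ll[u]^2Y^{2\vartheta+1/2}$. Hence $U_Y(s)\ll[u]\,|s|\,Y^{\vartheta-1/4-\sigma}$, and $U$ is holomorphic in $\sigma>\vartheta-\frac14$. This half-plane contains the line $\sigma=\sigma_0$.

For $T\ge1$ we also have, by (3),
$$\int_{-T}^T|U_Y(\sigma_0+it)|^2dt\ll[u]^2\min\big((T+Y)Y^{-\vartheta},\ T^2Y^{\vartheta-1}\big).$$
The first bound comes from applying the mean value theorem [12] to the sum in $U_Y$ and Plancherel's formula to the integral. The second is Plancherel's formula for $U_Y(s)/s$. We use the first when $Y^{1-\vartheta}\le T$ and the second otherwise. Summing over $Y$ by Minkowski's inequality, we conclude that
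$$U(s)\ll[u]\,|s|\quad(\sigma\ge\sigma_0),\qquad\int_{-T}^T|U(\sigma_0+it)|^2dt\ll[u]^2T. \tag{9}$$

Next we record some facts about $G$. Fix a bi-invariant metric and a maximal torus with Lie algebra $\mathfrak t$, and regard class functions as functions of $\theta\in\mathfrak t$. Let $\kappa_\rho\gg1$ be the Laplace eigenvalue of $\chi_\rho$. Every weight $w$ of $\rho$ satisfies $|w|^2\le\kappa_\rho$. Outside types $A_1$ and $A_2$ each simple root occurs in at least three positive roots, so Weyl's dimension formula gives $\kappa_\rho\ll D^{2/3}$. In particular the number of $\rho$ of dimension at most $y$ grows polynomially in $y$. Put $\Delta(\theta)=\prod_{\alpha>0}|2\sin\frac12\langle\alpha,\theta\rangle|$. Then
$$|\nabla\chi_\rho|\le D\kappa_\rho^{1/2},\qquad\|\operatorname{Hess}\chi_\rho\|\le D\kappa_\rho,\qquad\chi_\rho\ll1/\Delta, \tag{10}$$
the last bound by Weyl's character formula.

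The Sato–Tate measure is the probability measure on the torus with density proportional to $\Delta^2$. Each $\chi_\rho$ with $\rho\in\mathcal R$ has mean zero for this measure. The gradient of a class function on $G$ is tangent to the torus at points of the torus. So Green's formula on $G$ shows that the bilinear product $\nabla\chi_\rho\cdot\nabla\overline{\chi_\tau}$ has mean $\kappa_\tau1_{\rho=\tau}$.

Choose independent random variables $\theta_p$ and $\eta_p$ as follows. The $\theta_p$ have the Sato–Tate distribution, while $\eta_p=p^{1/80}$ with probability $p^{-1/80}$ and $\eta_p=0$ otherwise. Let $\mathcal E$ consist of $2$ and the primes with $\eta_p\ne0$. Almost surely (2) holds, by Chebyshev's inequality and the Borel–Cantelli lemma. Almost surely we also have, by the law of large numbers,
$$\sum_{p\le x}1/\Delta(\theta_p)\ll x. \tag{11}$$

Write $\iota'=(\tau,\psi')$ for a second element of $\mathcal I$, with dimension $D'$ and conductor $f'$. The variable
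$$g_{\rho\tau}(p)=\eta_p\,\kappa_\tau^{-1}\,\nabla\chi_\rho(\theta_p)\cdot\nabla\overline{\chi_\tau}(\theta_p)-1_{\rho=\tau}$$
has mean zero and is $\ll D^{4/3}D'p^{1/80}$. List the sequences
$$\frac{\psi(p)\chi_\rho(\theta_p)}D\qquad\text{and}\qquad\frac{\psi(p)\overline{\psi'(p)}\,g_{\rho\tau}(p)}{D^{4/3}D'p^{1/80}}$$
as $Z_r(p)$, $r=1,2,\dots$, in such a way that $\log r\ll\log(Df)$ and $\log r\ll\log(DD'ff')$ respectively. Each consists of independent, uniformly bounded variables of mean zero. Almost surely
$$\sum_{y<p\le z}Z_r(p)p^{-it}\ll\sqrt{(z-y)\log\big(rz(2+|t|)\big)} \tag{12}$$
for all $r$, all real $t$, and all integers $1\le y<z$. Indeed, if the implied constant is large, Hoeffding's inequality bounds the probability of failure by $4(rz(2+|t|))^{-6}$. This is summable over $r$, $y$, $z$ and $t\in z^{-2}\mathbb Z$. The finitely many exceptions are absorbed into the constant, and moving $t$ by $z^{-2}$ changes the sum by $O(1)$. We fix once and for all an outcome for which (2), (11) and (12) hold.

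We can now define the $A_p$. Suppose we are given step functions $c_\iota$, for $\iota\in\mathcal I$, with
$$c_{\bar\iota}=\overline{c_\iota},\qquad N(c_\iota)\ll\varepsilon w_\iota. \tag{13}$$
Put $A_2=g$, and for $p>2$ put
$$h_p=\eta_p\sum_{\iota'\in\mathcal I}c_{\iota'}(p)\overline{\psi'(p)}\,\frac{\overline{\chi_\tau}}{\kappa_\tau},\qquad\xi_p=\nabla h_p(\theta_p),\qquad A_p=\exp(\theta_p+\xi_p).$$
The function $h_p$ is real by (13). Note that $A_p=\exp\theta_p$ for $p\notin\mathcal E$.

By (4) we have $c_\iota(p)\ll N(c_\iota)p^{-1/36}$. Since $\sum_{\iota'}w_{\iota'}D'$ converges, (10) shows that $\|\operatorname{Hess}h_p\|\le\frac12$ everywhere if $\varepsilon$ is small. Moreover $\xi_p\ll p^{1/80}\sum_{\iota'}D'|c_{\iota'}(p)|$, so that
$$\sum_p|\xi_p|^2p^{-21/40}\ll1. \tag{14}$$
For each root $\alpha$, the function $h_p$ is invariant under reflection in the hyperplanes $\langle\alpha,\theta\rangle\in2\pi\mathbb Z$, and so $\langle\alpha,\nabla h_p\rangle$ vanishes on them. The bound on the Hessian then shows that $|\langle\alpha,\xi_p\rangle|$ is at most half the distance from $\langle\alpha,\theta_p\rangle$ to $2\pi\mathbb Z$. Hence
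$$\Delta(\theta_p+\xi_p)\gg\Delta(\theta_p). \tag{15}$$

Fix $\iota$, let $K$ be the Euler product attached to $c_\iota$, and define $B$ by $L(s,\rho,\psi)=B(s)K(s)$ for $\sigma>1$. We claim that $\log B$ extends holomorphically to a neighbourhood of the half-plane $\sigma\ge\sigma_0$, and that
$$\log B(s)\ll D\sqrt{\mathcal L}\quad(\sigma\ge\sigma_0),\qquad\text{where }\mathcal L=\log\big(f(2+|t|)\big). \tag{16}$$
The linear dependence on $D$ is what will allow us to treat all $\rho$ at once. In checking powers of $D$ we may assume that $D\ge100$, so that $\sigma_0=\frac{59}{80}$.

The prime $2$ and the higher prime powers contribute $O(D)$ to $\log B$. What remains is $\sum_{p>2}\big(\psi(p)\chi_\rho(A_p)-c_\iota(p)\big)p^{-s}$. Put $P=D^{7/2}$. By (10), (11) and (15), the primes up to $P$ contribute $\ll P^{1-\sigma_0}\ll D$. For $p>P$, Taylor's formula gives
$$\begin{aligned}\psi(p)\chi_\rho(A_p)-c_\iota(p)={}&\psi(p)\chi_\rho(\theta_p)+\sum_{\iota'}c_{\iota'}(p)\psi(p)\overline{\psi'(p)}g_{\rho\tau}(p)+O\big(D^{5/3}|\xi_p|^2\big)\\&+\sum_{\psi'\ne\psi}c_{(\rho,\psi')}(p)\psi(p)\overline{\psi'(p)}-1_{p\mid f}\,c_\iota(p),\end{aligned} \tag{17}$$
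where the second line is absent in the untwisted case. By (12) and partial summation on dyadic intervals, the first term on the right contributes $\ll D\sqrt{\mathcal L}$. By (14) the error term contributes $\ll D^{5/3}P^{21/40-\sigma_0}\ll D$.

We estimate the two sums in (17) block by block. There are $\ll Y^{1-\vartheta}$ blocks with $Y\le x_I<2Y$. So (4) and Cauchy's inequality give, for fixed $a<\vartheta-\delta$,
$$\sum_{x_I\ge P/2}|c(I)|\,x_I^{a-\sigma_0}\sqrt{\log x_I}\ll N(c)\,P^{a-\vartheta+\delta}\sqrt{\log P}. \tag{18}$$
For the sum over $\iota'$ we apply (12) in each block, and then (18) with $a=\frac\vartheta2+\frac1{80}$. The exponent $a-\vartheta+\delta$ is negative, and it is at most $-\frac14$ when $D\ge100$. This sum therefore contributes
$$\ll D^{4/3}P^{a-\vartheta+\delta}\sqrt{\mathcal L\log P}\,\sum_{\iota'}w_{\iota'}D'\sqrt{\log(D'f')}\ll D\sqrt{\mathcal L}.$$

In the twisted case, $\psi\overline{\psi'}$ is a non-principal character modulo $ff'$ whenever $\psi'\ne\psi$. By [15] we may move the contour in Perron's formula to the line $\frac78+1/\log x_I$. This gives, for every subinterval $I'$ of a block $I$,
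$$\sum_{p\in I'}\psi(p)\overline{\psi'(p)}p^{-it}\ll x_I^{7/8}\log^2\big(x_Iff'(2+|t|)\big).$$
Combining this with the trivial bound $x_I^{15/16}$, with weights $\frac14$ and $\frac34$, we see that the sum is $\ll x_I^{\vartheta-1/64}\sqrt{\mathcal L\log x_I\log2f'}$. Since $\delta<\frac1{64}$, (18) shows that the sum over $\psi'$ in (17) contributes $\ll\sqrt{\mathcal L}$. The last term contributes $\ll\sum_{p\mid f}p^{-1/2}\ll\sqrt{\mathcal L}$.

All these series converge locally uniformly in $\sigma>\sigma_0-\frac1{1000}$, and uniformly for all step functions satisfying (13). This proves (16). It also shows that $B(s)$ is continuous under pointwise convergence of such step functions.

We are ready to set up the fixed point problem. Let $b=\frac34-\frac1{1600}$, and let $\mathcal H$ be the Hilbert space of functions on $(0,\infty)$ with
$$\|m\|^2=\int_0^\infty|m(x)|^2\big(x^{-1}+x^{1-2b}\big)\,dx<\infty.$$
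For $m\in\mathcal H$ the transform $M(s)=\int_0^\infty m(x)x^{-s}dx$ converges absolutely in $b<\sigma<1$. Let $\mathcal C$ be the set of families $(m_\iota)_{\iota\in\mathcal I}$ with $m_{\bar\iota}=\overline{m_\iota}$ and $\|m_\iota\|\le\varepsilon w_\iota$. With the product of the weak topologies, $\mathcal C$ is convex, compact and metrizable.

To produce the zeros in (iii) we introduce fixed functions $e_\iota$, with transforms $E(s)=\int e_\iota(x)x^{-s}dx$. If $\psi\ne1$ let $e_\iota=0$. If $\psi=1$, put $\beta=\frac34-\frac\delta2$ and $Y=Y_0^D$, and let $e_\iota$ be the multiple of the indicator function of $(Y,2Y)$ for which $E(\beta)=-1$. Then $[e_\iota]\ll Y^{-\delta/2}\log Y$. So $[e_\iota]\le\varepsilon w_\iota$ once $Y_0>x_0$ is large enough.

Given a point of $\mathcal C$, define $c_\iota$ by (6) with $u=m_\iota+e_\iota$. Then $[u]\ll\varepsilon w_\iota$, so (13) follows from (7), and we obtain a sequence $(A_p)$. Fix $\iota$ and drop it from the notation. For $\frac34<\sigma<1$ we have $K-M=X$, where
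$$X(s)=1+E(s)+U(s)-\int_0^{x_0}m(x)x^{-s}dx. \tag{19}$$
The last integral is holomorphic for $\sigma<1$, and it is $O(\varepsilon)$ for $\frac12\le\sigma\le\frac9{10}$. By (9), $X$ is holomorphic in a neighbourhood of the strip $\sigma_0\le\sigma\le\frac9{10}$ and grows at most polynomially there. Moreover
$$\int_{-T}^T|X(\sigma_0+it)|^2dt\le C^DT\qquad(T\ge1). \tag{20}$$

For $a=\sigma_0$ or $a=\frac9{10}$, and $\sigma\ne a$, put
$$J_a(s)=\frac1{2\pi i}\int_{(a)}\gamma(z)B(z)X(z)\,e^{D(z-s)^2}\frac{dz}{z-s}.$$
Imitating the approximate functional equation, we define
$$\Phi(s)=J_{9/10}(s)+\omega\overline{J_{9/10}}(1-s),\qquad R(s)=\frac{J_{\sigma_0}(s)+\omega\overline{J_{\sigma_0}}(1-s)}{\gamma(s)B(s)}.$$
The function $\Phi$ is holomorphic in $\frac1{10}<\sigma<\frac9{10}$ and bounded in $\frac15\le\sigma\le\frac45$. By its definition it satisfies $\Phi(s)=\omega\overline\Phi(1-s)$. Since $\sigma_0>\frac12$, the function $R$ is holomorphic in $\sigma>\sigma_0$. Moving both contours in $\Phi$ to the line $\sigma_0$, we pass only the pole at $z=s$ in the first integral, and find that
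$$\Phi=\gamma B\,(X+R)\qquad(\sigma_0<\sigma<\tfrac9{10}). \tag{21}$$

We now show that $R$ is small. Put $Q(t)=q\prod_j(1+|t|+\mu_j)$, so that
$$Q(t)\ge\max\big(\Lambda,\ f(1+|t|)\big)^D. \tag{22}$$
By Stirling's formula, for $\frac12\le\sigma\le1$ the derivative of $\log|\gamma(s)|$ with respect to $\sigma$ is at least $\frac12\log Q(t)-O(D)$, and its derivative with respect to $t$ is $O(D)$. Also, for fixed $C$, we have $\exp(CD\sqrt{\mathcal L})\le C_1^DQ(t)^{\delta/200}$ with another constant $C_1$. So (16) gives, for $z=\sigma_0+iv$ and $\sigma_0\le\sigma\le1$,
$$\Big|\frac{\gamma(z)B(z)}{\gamma(s)B(s)}\Big|\le C^De^{CD|t-v|}\,Q(t)^{\delta/200-(\sigma-\sigma_0)/2}.$$
When $\sigma_0+\frac\delta4\le\sigma\le1$, the kernels in both terms of $R$ are $\ll e^De^{-D(t-v)^2}$. In this range, therefore,
$$|R(s)|\le C^DQ(t)^{\delta/200-(\sigma-\sigma_0)/2}\int_{-\infty}^\infty|X(\sigma_0+iv)|\,e^{-(t-v)^2}dv. \tag{23}$$

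If $b\le\sigma\le1$ then $\sigma-\sigma_0\ge0.95\,\delta$. By (3) and (22), the square of the power of $Q(t)$ in (23) is then at most
$$Q(t)^{-0.02\delta}\,Q(t)^{-0.92\delta}\le\Lambda^{-D/4000}f^{-6}(1+|t|)^{-1.02}.$$
Using Cauchy's inequality and (20), we deduce that
$$\int_{-\infty}^\infty|R(\sigma+it)|^2dt\le C^D\Lambda^{-D/4000}f^{-6}\qquad(b\le\sigma\le1).$$
By the Paley–Wiener theorem for a strip, $R(s)=\int_0^\infty\tilde m(x)x^{-s}dx$ in $b<\sigma<1$, for a unique $\tilde m\in\mathcal H$, and $\|\tilde m\|^2\le C^D\Lambda^{-D/4000}f^{-6}$. If $\Lambda$ is large enough, this gives $\|\tilde m_\iota\|\le\varepsilon w_\iota$ for all $\iota$ simultaneously. Replacing $\iota$ by $\bar\iota$ replaces $B$, $X$ and $\omega$ by $\overline B$, $\overline X$ and $\bar\omega$, so $\tilde m_{\bar\iota}=\overline{\tilde m_\iota}$. Thus $(m_\iota)\mapsto(\tilde m_\iota)$ maps $\mathcal C$ into itself.

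This map is continuous. Along a convergent sequence in $\mathcal C$, every integral in (6) converges to its value at the limit point. Hence so does every $c_\iota(p)$, and so does $B(z)$. The same is true of each $U_Y(z)$, and of $X(z)$ by our uniform bound for $U_Y$. By dominated convergence it is true of $R(s)$ for each $s$ with $b<\sigma<1$. A function in $\mathcal H$ is determined by its transform, so the bounded sequence of functions $\tilde m_\iota$ has only one weak limit point, namely the image of the limit.

By the Schauder–Tychonoff theorem the map has a fixed point. Take the corresponding sequence $(A_p)$. For every $\iota$ we now have $R=M$ in $b<\sigma<1$, and so (21) reads
$$\Phi(s)=\gamma(s)B(s)K(s)\qquad(\tfrac34<\sigma<\tfrac9{10}).$$
By (5) and (16), $BK$ is a zero-free holomorphic continuation of $L(s,\rho,\psi)$ to $\sigma>\frac34$, of at most polynomial growth. Hence $\Phi$ continues to $\sigma>\frac1{10}$, and by its functional equation to the whole plane. It is bounded in vertical strips and of finite order. This proves (i), in the twisted case as well. We saw above that $\sum(\chi_\rho(A_p)-c_{(\rho,1)}(p))p^{-s}$ and $\sum c_{(\rho,1)}(p)p^{-s}$ both converge in $\sigma>\frac34$, so (ii) follows too.

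It remains to prove (iii). Take $\psi=1$. For large $Y_0$ the disc $|s-\beta|\le1/\log Y$ lies in the strip $\max(\frac35,\sigma_0+\frac\delta4)<\sigma<\frac34$. In this disc $E(s)=-Y^{\beta-s}+O(1/\log Y)$. So (9), (19), (21) and (23) give
$$\frac{L(s,\rho)}{B(s)}=1-Y^{\beta-s}+O\Big(\varepsilon+\frac1{\log Y_0}+C^D\Lambda^{-D/800}\Big).$$
On the boundary of the disc $|1-Y^{\beta-s}|\ge\frac14$. With $\varepsilon$, $Y_0$ and $\Lambda$ chosen in that order, the error term is smaller than $\frac14$ for every $\rho$. By Rouché's theorem $L(s,\rho)$ has a zero in the disc, and the Theorem is proved.
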